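# Streaming Complexity of Depth-First Search: $n^{1+\varepsilon}$ Space in $o(\log(1/\varepsilon))$ Passes

Claude

*Autonomous unpublished manuscript*

## Abstract

In the insertion-only streaming model, the edges of an $n$-node graph are read sequentially in $p$ passes. We study the space needed to compute a depth-first search (DFS) tree of an undirected graph in this model. Chang, Farach-Colton, Hsu, and Tsai [STACS 2020] gave an $\tilde O(n^2/p^2)$-space algorithm, which needs about $\sqrt n$ passes to reach near-linear space. For a constant number of passes, the best published bound is $O(n^{3/2}\log n)$, due to Cheung, Tsai, and Yen.

We give a randomized $p$-pass algorithm that uses $n^{1+p^{-\Omega(p)}+o(1)}$ space. In particular, for every small constant $\varepsilon>0$, a DFS tree can be computed with $O(n^{1+\varepsilon})$ space in $O(\log(1/\varepsilon)/\log\log(1/\varepsilon))$ passes. We also show that the two-party one-way communication complexity of the problem is $n^{1+o(1)}$.

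## 1 Introduction

A DFS tree of a connected undirected graph is a rooted spanning tree such that every edge of the graph joins a node to one of its ancestors. Such trees underlie the classical algorithms for articulation points, bridges, and planarity. They are hard to compute from a stream, because each step of the usual search depends on all earlier steps.

In the *insertion-only* model, the edges arrive in an arbitrary order and may be read several times. In the *turnstile* model, the stream also contains deletions. Khan and Mehta [7] computed a DFS tree in $\lceil n/k\rceil$ passes with $\tilde O(nk)$ space. Chang, Farach-Colton, Hsu, and Tsai [4] adapted the parallel algorithm of Aggarwal and Anderson [1]. For $p\le\sqrt n$ passes, they obtained space $\tilde O(n^2/p^2)$ in the insertion-only model and $\tilde O(n^3/p^4)$ in the turnstile model. Recently, Cheung, Tsai, and Yen [5] showed that a single pass can be done with $O(n^{3/2}\log n)$ bits in the insertion-only model, and needs $\Omega(n^2)$ bits in the turnstile model.

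In this paper, we show that in the insertion-only model the exponent of the space bound approaches $1$ faster than exponentially in the number of passes. Space is measured in bits, logarithms are to base $2$, $\tilde O$ hides polylogarithmic factors, and w.h.p. means with probability $1-1/n^{\Omega(1)}$. We assume that $n$ is sufficiently large.

**DFS Trees:** Our main result is the following tradeoff.

**Theorem 1.** *In the insertion-only model, for all integers $a\ge1$ and $r\ge2$, there is a randomized algorithm that w.h.p. computes a DFS tree of an $n$-node connected simple undirected graph, rooted at any given node, in $a+24r+27$ passes using*
$$n^{1+r^{-a}+O(1/\log\log n)}$$
*space. The constant in the $O(\cdot)$ is absolute.*

For $p\ge200$ passes, we may take $a=\lceil p/3\rceil$ and $r=\lfloor p/50\rfloor$. This gives the next corollary.

**Corollary 2.** *In the insertion-only model, a DFS tree can be computed w.h.p. in $p\ge200$ passes using $n^{1+p^{-\Omega(p)}+O(1/\log\log n)}$ space. Hence, for every small constant $\varepsilon>0$, space $O(n^{1+\varepsilon})$ suffices with $O(\log(1/\varepsilon)/\log\log(1/\varepsilon))$ passes.*

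**One-Way Communication:** The final memory of the algorithm remains sufficient when arbitrary edges are added later.

**Corollary 3.** *Every $n$-node graph $G$ has a summary of $n^{1+O(1/\log\log n)}$ bits with the following property. Given the summary, any graph $G'$ on the same nodes with $G\cup G'$ connected, and any root, one can compute a DFS tree of $G\cup G'$.*

Thus a two-party one-way reduction cannot prove an $n^{1+\Omega(1)}$ lower bound for a single pass.

We do not settle whether one pass, or any fixed number of passes, suffices with $n^{1+o(1)}$ space. We also do not bound the running time. Between passes, the algorithm finds certain subgraphs of its stored edges by exhaustive search, which stays within the space bound.

### 1.1 Technical Overview

**Bundles:** Our starting point is an idea of Cheung, Tsai, and Yen [5]. They remove ladders from the graph. A DFS can traverse a ladder from any entry node in an almost fixed order, so only a few edges from each outside node to the ladder matter.

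Ladders need not exist in graphs with $o(n^{3/2})$ edges. We replace them by *bundles*, which exist in all graphs with at least $n^{1+c/\log\log n}$ edges, for a suitable constant $c$. Bundles tolerate the removal of a few nodes, and they can be merged into larger bundles. If the nodes are partitioned into singletons and bundles with few adjacent pairs of parts, then one more pass yields a DFS tree.

**Merging:** Whenever the stored edges join many pairs of parts, we merge many parts into one bundle. The construction adapts familiar tools:

- the absorbing method [10], with the standard absorber made of a cycle and rungs (see [2, 6] for recent uses in sparse expanders);
- expanders obtained as density-maximal subgraphs [8, 11];
- routing by random walks [3].

The additional difficulty here is that the vertices of the expander may themselves be bundles, which have to be covered almost exactly.

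**Few Passes:** Filtering by edge sampling, as in [9], gains a factor of about $n^\varepsilon$ per pass, and so would need about $1/\varepsilon$ passes. Two observations remove this bottleneck.

First, a bundle found in a random $1/D$ fraction of the edges has $\Omega(D)$ nodes. So one pass in near-linear space packs *large* bundles until the remaining graph has average degree about $D$. We do this for $D=n^{1/r},n^{1/r^2},\dots,n^{1/r^a}$.

Second, the edges left to handle at scale $D$ all touch only about $n/D$ parts. The ways in which these parts can be regrouped have short descriptions. This lets us gain a factor $D^{\Omega(1)}$ every two passes, while still storing only $n^{1+o(1)}$ edges. Each scale then needs $O(r)$ passes, and all scales share these passes.

### 1.2 Paper Organization

Section 2 defines bundles and describes the last pass. Section 3 shows how to merge parts into a bundle, and Section 4 uses this to compress a stored graph. Section 5 presents the streaming algorithm and proves Theorem 1 and Corollary 3.

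## 2 Bundles

In this section, we define bundles and prove their basic properties. Let $H$ be the graph of permanently stored edges; it only grows. Nodes are colored black or white. In Sections 2 and 3, every path of nodes is understood to lie in $H$ and to alternate in color.

**Definition 4.** A *bridge* from $x$ to $y$ *over* a path $P$ consists of:

- an $x$–$y$ path $B$ with at least one inner node;
- disjoint subpaths $Q_1,\dots,Q_k$ of $P$ that avoid $x$ and $y$;
- for each $i$, a path $Q_i'$ with the same ends as $Q_i$ and with $V(Q_i')\subseteq V(Q_i)$.

We require that the inner nodes of $B$ are exactly the nodes of $\bigcup_i (V(Q_i)\setminus V(Q'_i))$. The *support* of the bridge is $\bigcup_iV(Q_i)$. To *use* the bridge is to replace each $Q_i$ by $Q_i'$ in $P$, which frees the inner nodes of $B$.

Let $t\ge4\lambda$. A colored node set $X$ is a *$(t,\lambda)$-bundle* if it is partitioned into two paths $P_1,P_2$, each with one black and one white end, such that the following holds. For each $i\in\{1,2\}$, all $x,y\in X$ of opposite colors, and every set $Z$ of at most $t$ nodes, there is a bridge from $x$ to $y$ over $P_i$ whose support has at most $\lambda$ nodes and avoids $Z$.

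Exchanging the two colors preserves this property.

**Lemma 5.** *Let $X$ be a $(t,\lambda)$-bundle.*

*(a) Every node of $X$ has more than $t$ neighbors of the opposite color in $H[X]$.*

*(b) If $|Z|\le t/2$, then any two distinct nodes $x,y\in X$ are joined by a path in $X$ that has between $1$ and $3\lambda$ inner nodes, none of them in $Z$.*

*Proof.* The first inner node of a bridge from $x$ is a neighbor of $x$, and it can be made to avoid any $t$ nodes. This gives (a).

For (b), take a bridge if the colors of $x$ and $y$ differ. Otherwise, pick $z\notin Z$ of the other color. Take a bridge from $x$ to $z$ avoiding $Z\cup\{y\}$, and then a bridge from $z$ to $y$ avoiding $Z$, $x$, and the first support. ∎

**Lemma 6.** *Let $X$ be a $(t,\lambda)$-bundle, and let $Z\subseteq X$ satisfy $7\lambda|Z|\le t$. Let $x_1,x_2\in Z$ be distinct black nodes and $y_1,y_2\in Z$ distinct white nodes. Then there are disjoint paths $P_i'$ from $x_i$ to $y_i$, for $i=1,2$, with inner nodes in $X\setminus Z$, that together miss at most $|Z|$ nodes of $X\setminus Z$. Moreover, there is a set $Z'\supseteq Z$ of at most $7\lambda|Z|$ nodes such that every subpath of $P_i$ avoiding $Z'$ is a subpath of $P'_i$.*

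*Proof.* Orient each $P_i$ from white to black, cut it into consecutive pairs, and delete the pairs that meet $Z$. At most $|Z|+2$ segments remain in total, each running from white to black.

Join $x_i$, the segments of $P_i$, and $y_i$, in this order, by bridges over $P_i$. This takes at most $|Z|+4\le2|Z|$ bridges in total. Choose them one at a time, each avoiding the deleted pairs, the ends of the segments, and the earlier supports. The set $Z'$ of all these nodes has size at most $2|Z|+3|Z|+2\lambda|Z|\le7\lambda|Z|$, so the choices are possible. Using the bridges gives $P_1'$ and $P_2'$. ∎

In particular, we can *extract* a node $v$ from a bundle by applying Lemma 6 to $v$ and four other nodes. At most six nodes, including $v$, leave the bundle. The rest is a $(t-35\lambda,\lambda)$-bundle, since a bridge over $P_i$ whose support avoids $Z'$ is a bridge over $P_i'$.

We next describe how a DFS traverses a bundle. For $A\subseteq X$, the *extreme* nodes of $A$ are its first $2\lambda+1$ and last $2\lambda+1$ nodes on each of $P_1$ and $P_2$. The following lemma plays the role of [5, Lemma 2.1].

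**Lemma 7.** *For every node $u$ of a $(t,\lambda)$-bundle $X$, there is a Hamiltonian path of $X$ starting at $u$ on which the last node of every nonempty $A\subseteq X$ is an extreme node of $A$.*

*Proof.* Say $u\in P_1$. Write $P_1=v_1\cdots v_{2k}$ so that $v_1$ has the color of $u$. Then $u=v_b$ with $b$ odd. Let $w$ be the end of $P_2$ with the color of $u$.

Follow $v_b,v_{b-1},\dots,v_1$, a bridge to $v_{b+1}$, the nodes $v_{b+1},\dots,v_{2k}$, a bridge to $w$, and finally what remains of $P_2$. Both bridges are taken over $P_2$, with disjoint supports avoiding $w$.

Let $z$ be the last node of $A$ on this path. If $z\in P_1$, then $z$ is the first or the last node of $A$ on $P_1$. If $z\in P_2$ is not extreme, then $2\lambda+1$ nodes of $A$ follow it on $P_2$. One of them lies outside both supports and is therefore visited after $z$, a contradiction. ∎

**Lemma 8.** *Suppose that the nodes are partitioned into singletons and bundles whose second parameter is at most $\lambda$, and that the edges of $G$ join $M$ pairs of distinct parts. Then one pass can store $O(\lambda M)$ edges that, together with the partition and $H$, suffice to compute a DFS tree of $G\cup G'$. Here the root, and the graph $G'$ with $G\cup G'$ connected, may be given after the pass.*

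*Proof.* For each ordered pair $(X,Y)$ of adjacent parts, consider the nodes of $X$ that have a neighbor in $Y$. Maintain the extreme ones, each with one edge to $Y$. If $X$ is a singleton, keep one edge to $Y$.

Run a DFS on the stored edges and $G'$. Whenever it first enters a bundle, let it follow the path of Lemma 7. Edges of $G'$ and edges inside a part then join ancestors to descendants.

Consider an edge $xy$ of $G$ with $x\in X$ and $y\in Y\ne X$, where $X$ is entered first. Let $z$ be the last node on the path through $X$ that has a neighbor in $Y$. An edge from $z$ to $Y$ is stored, and $Y$ is unvisited when $z$ is discovered. So $Y$ is entered before $z$ is finished, and all of $Y$ descends from $z$. Since $z$ is $x$ or a descendant of $x$, the node $x$ is an ancestor of $y$. ∎

## 3 Merging Parts into a Bundle

In this section, we show that a dense set of edges between parts yields a new bundle.

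**Parameters.** Let $L=\lfloor(\log\log n)/20\rfloor$, and define
$$\lambda_0=\lceil\log^{30}n\rceil,\quad\lambda_{j+1}=\lambda_j^3,\qquad t_L=\lambda_L,\quad t_j=t_{j+1}^{16},\qquad q_j=t_{j+1}^{13},$$
$$g=n^{2/L},\qquad d=g^2,\qquad K=g^3,\qquad\kappa=Lt_0+1.$$
Then $K=n^{O(1/\log\log n)}$ and $t_0=\lambda_0^{48^L}\le2^{\sqrt{\log n}}$. So every fixed power of $t_0$ or $\kappa$ is less than $g$.

We maintain a partition of the nodes into *parts*. A part is either a singleton, of *level* $0$, or a bundle of some level $j\in[1,L-1]$. A bundle of level $j$ is a $(t_j/2,\lambda_j)$-bundle.

Let $E\subseteq H$, and put $\deg_E(X)=\sum_{v\in X}\deg_E(v)$. A node $v$ of a level-$j$ bundle $X$ is *heavy* if $\deg_E(v)>\deg_E(X)/q_j$.

A nonempty set $E'\subseteq E$ is *uniform* if $|E'|\ge|E|/\log^4n$ and the parts it touches split into sides $1$ and $2$ such that:

- every edge of $E'$ joins the two sides, and all pairs of parts joined by $E'$ are joined by the same number $\mu$ of its edges;
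- the parts $X$ on side $i$ have the same level and satisfy $\Delta_i\le\deg_E(X)<2\Delta_i$, for some $\Delta_i$;
- on a side consisting of bundles, all ends of edges of $E'$ have the same color.

We call $E'$ *dense* if the number of pairs of parts it joins exceeds $d$ times the number of parts it touches.

**Lemma 9.** *Suppose that no node is heavy and that $E'$ is uniform and dense. Let $j$ be the larger of the levels of its two sides. Then there are a set $\mathcal M$ of parts and a $(t_{j+1},\lambda_{j+1})$-bundle $X^*\subseteq\bigcup\mathcal M$ such that:*

*(a) all parts of $\mathcal M$ have level at most $j$, and at least $g$ of them have level $j$;*

*(b) $X^*$ contains every singleton of $\mathcal M$, and all but at most $t_j/2$ nodes of each bundle of $\mathcal M$;*

*(c) if a node set $S$ contains an end of every edge of $E'$, then at least $|\mathcal M|/t_0$ parts of $\mathcal M$ meet $S$.*

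The rest of this section proves Lemma 9. Write
$$T=t_{j+1},\quad\lambda=\lambda_j,\quad\theta=T^6,\quad\phi=\frac1{128\log^5n},\quad\ell=\lceil\log^{12}n\rceil,\quad\nu=20\ell\lambda.$$
Then $T\ge\lambda^3$, and every bundle touched by $E'$ is a $(T^{16}/2,\lambda)$-bundle. By coloring singletons and exchanging colors in bundles, we may assume that the ends of $E'$ are black on side $1$ and white on side $2$. Give a part $N$ the *weight* $w(N)=\theta$ if it is a singleton and $w(N)=\theta^2$ if it is a bundle.

### 3.1 Finding an Expander

The following observation is used here and again in Section 5.

**Lemma 10.** *Select pairs from a set of at most $n$ vertices independently, each with probability at most $\sigma$. With probability at least $1-n^{-18}$, every subgraph of selected pairs with minimum degree at least $40\log n$ has more than $1/(2\sigma)$ vertices.*

*Proof.* Let $k\le1/(2\sigma)$ and $b=\lceil20k\log n\rceil$. The probability that some $k$ vertices span $b$ selected pairs is at most $n^k\binom{k^2}b\sigma^b\le n^k(k\sigma)^b\le n^{-19k}$. Sum over $k$. ∎

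**Lemma 11.** *There is a bipartite graph $\Gamma$ whose vertices are parts and whose edges are edges of $E'$, at most one per pair of parts, such that:*

*(i) no node of a bundle is an end of two edges of $\Gamma$;*

*(ii) $\phi w(N)\le\deg_\Gamma(N)\le101w(N)$ for every part $N$ of $\Gamma$, and at least $\phi w(A)$ edges leave every set $A$ of parts having at most half the total weight;*

*(iii) each side of $\Gamma$ has at least $\theta g$ parts.*

*Proof.* Let side $i$ have $n_i$ parts, each of weight $w_i$, and let $E'$ join $m$ pairs of parts. A part on side $i$ has at most $\delta_i=2\Delta_i/\mu$ neighbors. Density gives $\delta_i\ge m/n_i>d$. Since $n_i\Delta_i\le2|E|$, we also have $n_i\delta_i\le4m\log^4n$.

Put $\sigma=\theta^2/d$, $p_1=w_2/(\sigma\delta_2)$, and $p_2=w_1/(\sigma\delta_1)$. These are at most $1$. Independently, keep each part on side $i$ with probability $p_i$, and select each of the $m$ pairs with probability $\sigma$. Represent a selected pair by a uniformly random one of its $\mu$ edges, and keep this edge if both parts are kept.

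Condition on keeping a given edge, and consider its end $v$ in a part $N$ on side $i$. The expected number of other kept edges at $N$ is at most $\delta_ip_{3-i}\sigma=w_i$. If $N$ is a bundle, then $v$ is not heavy, so the expected number of other kept edges at $v$ is at most $w_i/T^{13}\le1/100$.

Discard an edge if one of its parts $N$ has more than $100w(N)$ other kept edges, or if it shares a node of a bundle with another kept edge. By Markov's inequality, a kept edge survives with probability at least $0.9$.

Let $m'$ be the number of surviving edges and $W$ the weight of the kept parts. With $\xi=m\sigma p_1p_2\ge n^{-4}/4$, we have
$$\mathbf E[m']\ge0.9\,\xi,\qquad\mathbf E[W]=\sigma p_1p_2(n_1\delta_1+n_2\delta_2)\le8\xi\log^4n.$$
So $m'-W/(16\log^4n)$ has expectation at least $0.4\xi$, and it never exceeds $n^2$. Hence there is an outcome in which it is positive and the conclusion of Lemma 10 holds. Fix such an outcome.

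Let $\alpha=1/\log n$. Choose a nonempty set $U$ of kept parts maximizing $f=e(U)/w(U)^{1+\alpha}$, where $e(U)$ counts the surviving edges inside $U$. Let $\Gamma$ be the graph induced on $U$. Since $W\le n^2$, we have $f\ge1/(64\log^4n)$. For $A\subseteq U$ with $w(A)\le w(U)/2$, maximality shows that the number of edges leaving $A$ is at least
$$f\left(w(U)^{1+\alpha}-w(A)^{1+\alpha}-w(U\setminus A)^{1+\alpha}\right)\ge f\,w(A)\,w(U)^\alpha(1-2^{-\alpha})\ge\phi w(A).$$

Some part has at most half the weight, so it has at least two neighbors. These have equal weights, so they too have at least two neighbors. Thus both sides have at least two parts, and every part has at most half the weight. This proves (ii), and (i) holds by construction.

By Lemma 10, $\Gamma$ has more than $d/(2\theta^2)$ parts. By (ii), each side has at least $\phi/(101\theta)$ times as many parts as the other. This gives (iii). ∎

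### 3.2 Routing Disjoint Paths

From now on, $\deg$ refers to $\Gamma$. A *port* is a node of a bundle that is an end of an edge of $\Gamma$. A set $F$ of nodes in the parts of $\Gamma$ is *$\eta$-sparse* if:

1. each bundle has at most $\eta\theta$ nodes in $F$;
2. for each part $N$, at most $\eta\deg(N)$ of the edges at $N$ have their other end in $F$;
3. if a port is in $F$, then so is the other end of its edge.

**Lemma 12.** *Let $F$ be $\eta$-sparse, where $T^{-4}\le\eta\le T^{-2}$. Consider a list of pairs of distinct nodes of $F$, in which each node occurs at most three times. The pairs can be joined by paths of at most $\nu$ nodes whose sets of inner nodes are nonempty, pairwise disjoint, and disjoint from $F$. These paths use only edges of $\Gamma$ and edges inside bundles, and adding their nodes to $F$ gives a $T\eta$-sparse set.*

*Proof.* The conductance of $\Gamma$ is at least $\phi/101$. By Cheeger's inequality [12], the second largest eigenvalue of its random walk is at most $1-(\phi/101)^2/2$. As $\Gamma$ is bipartite, its spectrum is symmetric. So after $k\ge\ell$ steps, the walk is at each part $N$ of the appropriate side with probability between $\frac12$ and $\frac32$ times $\deg(N)/|E(\Gamma)|$.

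We process the pairs in order, adding each path to $F$. We stop if $F$ ceases to be $T\eta$-sparse.

*One pair.* For a pair $(x,y)$, take a random walk of length $2\ell$ or $2\ell+1$, as parity requires, from the part of $x$, conditioned to end at the part of $y$. Split it after $\ell$ steps, and read the second half backwards. By the estimate above and reversibility, each half takes any given value with at most three times the probability that an unconditioned walk from the same start does.

Call the walk *legal* if no step of either half enters a part through a node of the current $F$. A step of an unconditioned walk does so with probability at most $T\eta\le1/T$. So the walk is legal with probability at least $1-3(2\ell+1)/T\ge1/2$. Draw it conditioned on being legal.

By legality and condition 3, both ends of every edge of the walk lie outside $F$. The only exceptions are a singleton $x$ at the first step and a singleton $y$ at the last step, and no edge has both ends in $F$. Erase the loops of the walk. Cross each bundle on the resulting path by Lemma 5(b), avoiding $F$ and all other ports; these are at most $\theta+101\theta^2$ nodes. This gives an $x$–$y$ path with an inner node and at most $(2\ell+2)(3\lambda+2)\le\nu$ nodes. Condition 3 is preserved.

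*Sparsity.* Start one unconditioned walk from each end of each listed pair. At most $3\eta\theta$ walks start in any bundle. At most three start at any singleton, and such a singleton is in the original $F$. By condition 2 and Lemma 11(ii), the expected number of walks at a part $N$ after one step is at most
$$\frac{3\eta}{\phi\theta}\deg(N).$$
This bound is a multiple of the stationary distribution, so it holds after every later step as well.

Given the past, each half of a drawn walk is dominated by six times an unconditioned walk. So, summed over all pairs, the conditional expectations of the number of visits are at most $O(\ell\eta\theta/\phi)$ for a bundle, and at most $O(\ell\eta/\phi)$ for a singleton outside the original $F$.

We use the Chernoff bound in the following form. If variables in $[0,R]$ have conditional expectations bounded by fixed numbers with sum at most $\Lambda$, then their sum exceeds $2\Lambda$ with probability at most $e^{-\Lambda/(3R)}$. Here $R\le2\ell+2$ and $\eta\theta\ge T^2$. So with positive probability the following hold for all parts:

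- each bundle is met by $O(\ell\eta\theta/\phi)$ paths;
- each part $N$ has $O(\ell\eta/\phi)\deg(N)$ neighboring singletons that are newly added to $F$.

A path adds at most $3\lambda+2$ nodes to a bundle, and $\lambda\ell/\phi=o(T)$, so condition 1 holds for $T\eta$. The second bound gives condition 2 for a part whose neighbors are singletons. If the neighbors of $N$ are bundles, then only the edges used at $N$ are newly counted in condition 2. There are $O(\ell\eta\theta/\phi)$ of them if $N$ is a bundle and at most six otherwise, hence at most $\eta\deg(N)$. So the process never stops early. ∎

### 3.3 Constructing the Bundle

**Switches.** Let $x$ and $y$ have opposite colors. Take two internally disjoint $x$–$y$ paths $R$ and $x\,z_1\cdots z_{2m}\,y$, with $m\ge1$. For $2\le k\le m$, add a *rung*, which is a path from $z_k$ to $z_{2m+2-k}$ through new nodes.

Regard $z_{2m}\,y\,R\,x\,z_1$ as a single edge that closes the cycle $z_1\cdots z_{2m}$. Each of the two perfect matchings of this cycle has exactly one edge between any two consecutive sets in the sequence
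$$\{z_1\},\ \{z_2,z_{2m}\},\ \dots,\ \{z_m,z_{m+2}\},\ \{z_{m+1}\}.$$
Together with the rungs, each matching therefore forms a path from $z_1$ to $z_{m+1}$. One of these paths covers all nodes of the construction. The other covers all nodes except those of $R$.

We call the first path a *switch* for $(x,y)$, and we call $R$ its *shuttle*. If the constituent paths have at most $\nu$ nodes each, the switch has at most $\nu^2$ nodes.

We now construct the two paths $P_1^*,P_2^*$ of $X^*$. Each will contain $T+3$ disjoint *networks* of switches.

**Step 1: Hubs.** A *hub* consists of a white node and a black node. Each network receives a set of hubs, and all nodes chosen in this step are distinct.

If $\Gamma$ contains bundles, give each network one hub in each bundle. In each bundle, also choose two black *terminals* $x_1,x_2$ and two white terminals $y_1,y_2$. Choose all these nodes among the non-ports. They form a $T^{-4}$-sparse set $F$, because $4(T+3)+4\le T^{-4}\theta$.

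Otherwise, let the two sides have $n'\ge n''$ singletons, where $n''\ge\phi n'/101$. Put $h=\lceil n'\log^2n/(\phi\theta)\rceil$. Order each side at random, pair up nodes in equal positions, and give successive blocks of $h$ pairs to the $2(T+3)$ networks. A given node has no neighbor among the hubs of a given network with probability at most $(1-\phi\theta/n')^h\le e^{-\log^2n}$. At most a $T^{-4}/2$ fraction of either side is chosen. By a Chernoff bound, we can fix the orders so that every node has a neighbor among the hubs of every network, and the hub nodes form a $T^{-4}$-sparse set $F$.

**Step 2: Links.** Arrange the hubs of each network in a balanced binary tree. For each tree edge, and each of its two directions, route a path from the black node of the first hub to the white node of the second, by Lemma 12. The first inner node of this path is white and its last inner node is black. Call these two nodes a *link*.

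**Step 3: Switches and cycles.** Apply Lemma 12 a second time, to join the two nodes of every hub and every link by two paths. Apply it a third time for two purposes:

- to add the rungs, so that every hub and link has a switch;
- for each $i\in\{1,2\}$, to join into one cycle the switches of the networks of $P_i^*$ and, for each bundle, a placeholder with ends $x_i$ and $y_i$.

The resulting set $F$ is $T^{-1}$-sparse.

**Step 4: Local switches.** This step applies only if one side consists of singletons and the other of bundles. Each singleton $v$ of $\Gamma$ is adjacent to at least $\deg(v)/2\ge2(T+3)$ ports outside $F$. Assign $T+3$ of them to each index $i\in\{1,2\}$. By Lemma 11(i), no port is assigned twice.

For each assigned port $u$, choose a new node $u'$ of the opposite color in its bundle, and build a *local* switch for $(u,u')$ inside that bundle. In each bundle, extend $x_i$ to a path that runs through all local switches of index $i$ and ends at a black node $x'_i$.

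All these paths are chosen greedily by Lemma 5(b), avoiding $F$, the other ports, and each other. They use at most $101\theta^2\cdot O(\lambda^2)\le T^{13}$ nodes per bundle. Where there are no local switches, put $x_i'=x_i$.

**Step 5: Filling the placeholders.** For a bundle $X$ of $\Gamma$, let $Z_X$ be the set of its nodes used so far. Then $|Z_X|\le2T^{13}$. Lemma 6 gives paths from $x'_i$ to $y_i$, which fill the placeholders, and a set $Z'_X$ of at most $T^{14}$ nodes.

Open each of the two cycles at an edge of one of its joining paths. The cycles alternate in color, so the resulting paths $P_1^*,P_2^*$ have ends of opposite colors. Let $X^*$ be their node set, and let $\mathcal M$ be the set of parts that meet $X^*$.

*Proof of Lemma 9.* We first check that $X^*$ is a $(T,\lambda_{j+1})$-bundle. Fix $i$, a black node $x$ and a white node $y$ of $X^*$, and a set $Z$ with $|Z|\le T$. Among the $T+3$ networks of $P_i^*$, choose one whose switches avoid $Z\cup\{x,y\}$. We connect $x$ to the white node of one of its hubs as follows.

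- If $\Gamma$ has only singletons, use the edge provided by Step 1.
- If $x$ belongs to a bundle $X$ of $\Gamma$, use a bridge over the $i$th path of $X$ to the hub in $X$. Choose its support to avoid $Z'_X\cup Z\cup\{x,y\}$. By Lemma 6, it is also a bridge over $P_i^*$.
- Otherwise, $x$ is a singleton handled in Step 4. One of its $T+3$ local switches of index $i$ avoids $Z\cup\{x,y\}$. Follow its shuttle from the port $u$ to $u'$, and continue from $u'$ as in the previous case.

Symmetrically, connect the black node of a hub to $y$. The third case can occur for only one of $x$ and $y$. If two old bridges are needed, choose the second to avoid the support of the first. The forbidden sets have fewer than $T^{16}/2$ nodes, so these bridges exist.

Between the two hubs, follow the path in the binary tree, alternately taking the shuttle of a hub and the shuttle of a link. The concatenation is a bridge from $x$ to $y$ over $P^*_i$. Its support avoids $Z$ and has size at most
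$$(4\log n+3)\nu^2+2\lambda\le\lambda^3=\lambda_{j+1}.$$

If $j\ge1$, then $\mathcal M$ contains all bundles of $\Gamma$. If $j=0$, it contains at least $h\ge n'/\theta$ singletons. In both cases, Lemma 11(iii) gives (a). A bundle $X$ loses at most $2|Z_X|\le t_j/2$ nodes, which gives (b).

Finally, each part of $\mathcal M$ has a neighbor in $\mathcal M$, along an edge of $\Gamma$ on $P_1^*$ or $P_2^*$. At least one of these two parts meets $S$. Since degrees in $\Gamma$ are less than $t_0$, this gives (c). ∎

## 4 Compressing Stored Edges

In this section, we apply Lemma 9 repeatedly, until a given set of stored edges joins few pairs of parts. From here on, a *pair* of parts may consist of a part and itself.

**Algorithm.** The procedure $\mathsf{Compress}(E_0)$ takes a set $E_0\subseteq H$. It sets $E=E_0$ and, while $E\neq\emptyset$, performs the first applicable step below.

1. If a node is heavy, extract it from its bundle. The bundle keeps its level.
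2. If at least half the edges of $E$ lie inside parts, delete those edges from $E$.
3. Otherwise, choose a uniform set $E'\subseteq E$. If it is not dense, delete it from $E$. If it is dense, replace the parts $\mathcal M$ of Lemma 9 by $X^*$, at level $j+1$.

Nodes left out by an extraction or a merge are *released* and become singletons.

A uniform set exists in Step 3. Split the parts into two sides so that at least $|E|/4$ edges cross. Classify these edges by the level, the value $\lfloor\log\deg_E(X)\rfloor$, and the color at each end, and keep the largest class. Round the number of edges between each pair of parts down to a power of two, and keep the multiplicity that accounts for the most edges. The total loss is a factor $O(L^2\log^3n)\le\log^4n$.

**Lemma 13.** *Start from a partition into singletons and $(t_1,\lambda_1)$-bundles of level $1$, each bundle having at least $g$ nodes. Make at most $\log n$ calls to $\mathsf{Compress}$. Then every call terminates, the requirements on parts in Section 3 are maintained, and the following hold.*

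*(a) If $X$ is a part at some time, then at every later time all but fewer than $\kappa$ of its nodes lie in one part. In particular, $X$ meets at most $\kappa$ parts.*

*(b) If $E_0$ touches $N$ parts before a call, then it joins at most $KN$ pairs of parts after the call.*

*(c) Suppose that a node set $S$ meets $k$ parts before a call and contains an end of every edge of $E_0$. Then at most $Kk$ of the old parts have a node in a bundle created during the call.*

*Proof.* **Extractions.** During a call, $\deg_E(X)$ never increases for a bundle $X$. If $X$ has level $j$, each extraction multiplies this degree by at most $1-1/q_j$. So $X$ undergoes at most $2q_j\log n$ extractions per call, and at most $2q_j\log^2n$ in total. Its first parameter drops by at most $70\lambda_jq_j\log^2n\le t_j/2$. The extractions release at most $t_j/2$ nodes. Including the merge that consumes it, $X$ releases at most $t_0$ nodes.

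**Levels.** At any time, let $b_j$ be the number of level-$j$ parts created so far, including the initial ones. Count all $n$ nodes as initial singletons. Then $b_{j+1}\le b_j/g$, and
$$b_0\le n+t_0\sum_{j\ge1}b_j\le n+2t_0b_0/g.$$
Thus $b_0\le2n$ and $b_L\le2n/g^L<1$. So level $L$ is never reached, and there are finitely many merges. The other steps either extract a node or shrink $E$, so each call terminates.

**Part (a).** The unreleased nodes of a bundle pass together through at most $L$ successive bundles, each of which releases at most $t_0$ nodes.

**Part (b).** Each deletion from $E$ removes at least a $1/\log^4n$ fraction of it, so there are at most $2\log^5n$ deletions. By (a), $E_0$ touches at most $\kappa N$ parts at any time. Hence the edges of one deletion join at most $d\kappa N$ pairs at that time, and at most $d\kappa^3N$ pairs later. The total is at most $KN$.

**Part (c).** Call a part *marked* if it meets $S$. Let $c$ be the number of marked parts consumed by merges during the call. By Lemma 9(c), at most $t_0c$ parts are consumed in total, so there are at most $t_0c/g$ merges.

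Every marked part is an old marked part, a new bundle, or a singleton released by one of these. Hence $c\le(t_0+1)(k+t_0c/g)$, which gives $c\le4t_0k$. An old part with a node in a new bundle was either consumed or released a singleton that was consumed. So there are at most $4t_0^2k\le Kk$ such parts. ∎

Applying (b) to the partition into singletons gives the following.

**Corollary 14.** *A graph on $N\le n$ nodes with more than $KN$ edges contains a $(t_1,\lambda_1)$-bundle, with respect to its own edges.*

*Proof.* Some merge must occur, and the first merge produces such a bundle. ∎

## 5 Depth-First Search Trees

In this section, we prove Theorem 1. We may assume that $a,r\le\lceil\log\log n\rceil$, since larger values change the exponent only by $O(1/\log\log n)$. Define the *scales*
$$D_0=n,\qquad D_i=\max\{n^{r^{-i}},K^{30}\}\quad(1\le i\le a).$$
Then $D_{i-1}\le D_i^r$.

### 5.1 Packing Large Bundles

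**Algorithm.** Initially, all nodes are *free*. In pass $i$, for $1\le i\le a$, sample each edge with probability $1/D_i$, and keep in a buffer the sampled edges between free nodes. As soon as the buffer contains a $(t_1,\lambda_1)$-bundle $X$:

- make $X$ a part of level $1$, so that its nodes are no longer free;
- copy the buffered edges inside $X$ to $H$;
- delete from the buffer all edges that touch $X$.

Empty the buffer after each pass. The nodes that are free after pass $a$ become singletons.

Let $U_i$ be the set of free nodes after pass $i$, with $U_0=V(G)$. Let $S_i=U_{i-1}\setminus U_i$.

**Lemma 15.** *These passes use $\tilde O(Kn)$ space. W.h.p., for each $i$, every bundle created in pass $i$ has more than $D_i/2$ nodes, and $G[U_i]$ has at most $3KnD_i$ edges.*

*Proof.* A new bundle must use the edge that has just arrived, so the buffer contains no bundle after each update. By Corollary 14, the buffer holds at most $Kn+1$ edges, and at most $K|X|+1$ edges are copied for a bundle $X$.

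By Lemma 5(a), a bundle has minimum degree at least $40\log n$ in the sampled graph. Lemma 10 then gives the bound on its size.

A fixed node set spanning more than $3KnD_i$ edges spans at most $Kn$ sampled edges with probability $e^{-\Omega(Kn)}$. By a union bound over the $2^n$ node sets, w.h.p. this happens for none of them. All sampled edges inside $U_i$ are in the buffer at the end of pass $i$, so the last claim follows. ∎

Let $A_i$ be the set of edges inside $U_{i-1}$ that have an end in $S_i$. Every edge of $G$ lies in some $A_i$ or inside $U_a$. Moreover,
$$|A_i|\le3KnD_{i-1}\le nD_i^{r+1}.$$
By Lemma 13(a), the set $S_i$ meets at most $2\kappa n/D_i$ parts at every later time.

### 5.2 Covering the Edges of All Scales

A *record* is a copy of the current partition together with a list of pairs of its parts. An edge is *covered* if it joins a listed pair in some record. We cover all of $A_1,\dots,A_a$ in rounds of two passes.

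Fix a scale $i$, and put $s=D_i^{1/6}\ge K^5$. Let $A$ be the set of uncovered edges of $A_i$ at the start of a round, and let $m\ge|A|$ be a known bound. Membership in $A$ can be tested when an edge arrives. Put $\sigma=\min\{1,ns/m\}$.

For each edge of $A$, designate an end in $S_i$ by a fixed rule. The *owner* of the edge is the part that contains its other end at the start of the round.

**First Pass.** Sample each edge of $A$ with probability $\sigma$, and group the sampled edges into *blocks*. The first $s^3$ sampled edges of each owner form one block. Every further sampled edge is a block by itself. Store each block independently with probability $1/s$. This can be done online with one counter and one coin per owner, and a fresh coin for each further edge. Let $B_i$ be the set of stored edges.

**Between the Passes.** For $i=1,\dots,a$ in turn, add $B_i$ to $H$ and call $\mathsf{Compress}(B_i)$.

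**Second Pass.** Sample the edges of $A$ afresh with probability $\sigma$. Make a record listing the pairs of current parts that are joined by a sampled edge.

All scales are handled in the same two passes, with independent randomness.

**Lemma 16.** *W.h.p., for each scale, a round stores $O(n)$ edges, lists at most $2K^2n$ pairs, and leaves at most $m/\sqrt s$ edges of $A$ uncovered. If $\sigma=1$, it leaves none.*

*Proof.* For a partition $\mathcal Q$, let $c(X,Y)$ be the number of edges of $A$ joining the classes $X$ and $Y$. Define
$$\Phi(\mathcal Q)=\sum_{\{X,Y\}}\min\{1,\sigma\,c(X,Y)\}.$$
The number of pairs joined by a $\sigma$-sample of $A$ is a sum of independent indicators, with mean between $\Phi(\mathcal Q)/2$ and $\Phi(\mathcal Q)$. We show that $\Phi\le K^2n$ in the second pass.

**The stored edges touch few parts.** W.h.p., at most $2ns$ edges are sampled in the first pass. So at most $2n/s^2$ owners have more than $s^3$ sampled edges. By Chernoff bounds, w.h.p. at most $2n/s$ owners have their first block stored, and $|B_i|=O(n)$.

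Let $\mathcal P$ and $\mathcal P'$ be the partitions just before and just after $\mathsf{Compress}(B_i)$. By Lemma 13(a), $B_i$ touches at most
$$\kappa\left(2n/s+2n/s^2+2n/D_i\right)\le3\kappa n/s$$
parts of $\mathcal P$. By Lemma 13(b), it joins at most $3K\kappa n/s$ pairs of $\mathcal P'$.

**There are few possible outcomes.** The partition $\mathcal P$ is independent of this round's sampling at scale $i$, so we condition on it. Let $W$ be the union of the parts of $\mathcal P$ that have a node in a bundle created by the call. By Lemma 13(c), there are at most $2K\kappa n/s^6$ such parts.

Let $\mathcal Q^*$ be the partition that agrees with $\mathcal P'$ on $W$ and with $\mathcal P$ outside $W$. Then $\mathcal P'$ refines $\mathcal Q^*$, so $B_i$ joins at most $3K\kappa n/s$ pairs of $\mathcal Q^*$.

To describe $\mathcal Q^*$ given $\mathcal P$, list the parts in $W$, list the fewer than $\kappa$ exceptional nodes of each from Lemma 13(a), and specify how the resulting pieces are grouped. This takes $O(K\kappa^2n\log n/s^6)\le n/s^5$ bits. So $\mathcal Q^*$ belongs to a family of at most $2^{n/s^5}$ partitions that depends only on $\mathcal P$.

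**The stored edges are representative.** Fix a member $\mathcal Q$ of this family with $\Phi(\mathcal Q)\ge n$. Except with probability $e^{-\Omega(n)}$, the sampled edges join at least $\Phi(\mathcal Q)/4$ pairs of $\mathcal Q$.

Condition on the sample, and assign each such pair to one block that joins it. A block receives at most $s^3$ pairs, and the blocks are stored independently with probability $1/s$. By a Chernoff bound, $B_i$ joins at least $\Phi(\mathcal Q)/(8s)$ pairs, except with probability $e^{-\Omega(n/s^4)}$.

Since $n/s^4\ge n^{1/3}$, a union bound makes this hold w.h.p. for all such $\mathcal Q$ at once. Consequently,
$$\Phi(\mathcal Q^*)\le24K\kappa n.$$
Every class of $\mathcal Q^*$ was a part at some time, so it meets at most $\kappa$ parts in the second pass. Joining classes cannot increase $\Phi$. Hence the partition in the second pass has $\Phi\le24K\kappa^3n\le K^2n$.

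**The second pass.** W.h.p., at most $2K^2n$ pairs are listed, and they include every pair with $\sigma c(X,Y)\ge10\log n$. Each other pair satisfies
$$c(X,Y)\le\frac{10\log n}\sigma\min\{1,\sigma\,c(X,Y)\}.$$
If $\sigma<1$, the number of uncovered edges is therefore at most
$$\frac{10K^2n\log n}\sigma=\frac{10K^2m\log n}s\le\frac m{\sqrt s}.$$
If $\sigma=1$, every edge of $A$ is sampled and hence covered. ∎

### 5.3 The Last Pass

*Proof of Theorem 1.* Run the $a$ passes of Section 5.1. Then run $12r+13$ rounds of Section 5.2. At scale $i$, start with $m=nD_i^{r+1}$, and divide $m$ by $\sqrt s=D_i^{1/12}$ after each round. After $12(r+1)$ rounds we have $m\le n$, so the last round has $\sigma=1$. Thus w.h.p. every edge of $A_1\cup\dots\cup A_a$ is covered.

Lemma 13 applies throughout, since the initial bundles have at least $g$ nodes and there are $a(12r+13)\le\log n$ calls to $\mathsf{Compress}$.

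The records list at most $2K^2n\log n$ pairs in total. By Lemma 13(a), the covered edges join at most $2\kappa^2K^2n\log n\le K^3n$ pairs of final parts. The other edges lie inside $U_a$, and there are at most $3KnD_a$ of them. So Lemma 8 yields a DFS tree with one more pass, storing $O(\lambda_L(K^3n+KnD_a))$ edges.

The number of passes is $a+2(12r+13)+1=a+24r+27$. Each object required between updates has a description no larger than $\tilde O(n+|H|)$ bits, or the size of the buffer, and can be found and checked by exhaustive search in comparable space. The total space is therefore
$$nD_aK^{O(1)}=n^{1+r^{-a}+O(1/\log\log n)}.$$
The algorithm aborts if it would exceed this bound, which w.h.p. does not happen. ∎

*Proof of Corollary 3.* The construction of the partition does not need $G$ to be connected. Take $r=2$ and $a=\lceil\log\log n\rceil$, and fix a successful run on $G$. The summary consists of the final partition with its paths, the graph $H$, and the edges stored in the last pass. Lemma 8 applies to every $G'$ and every root. ∎

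## 6 Conclusion

In this paper, we showed that a DFS tree can be computed in the insertion-only model with $p$ passes and $n^{1+p^{-\Omega(p)}+o(1)}$ space. We also showed that every graph has a summary of size $n^{1+o(1)}$ that supports DFS after arbitrary edge insertions.

The main open question is whether a single pass suffices with $n^{1+o(1)}$ space, or even $\tilde O(n)$ space. By Corollary 3, a polynomial lower bound obtained from one-way communication would have to involve more than two players. An intermediate goal is to achieve $n^{1+o(1)}$ space with a fixed number of passes. In our algorithm, the obstacle is that the scales in Section 5.1 are packed one after another.
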